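\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Qbar}{\overline{\QQ}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title{Counting Polynomials with a Primitive Galois Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
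\subjclass[2020]{Primary 11R32, 11R09; Secondary 11R45, 11G35, 20B15}

\begin{document}
\begin{abstract}
    Let $G$ be a primitive permutation group of large degree $n$ and of order at most $2^{n^c}$, where $c>0$ is an absolute constant.
    This includes all elemental primitive groups of large degree other than $A_n$ and $S_n$.
    We prove an asymptotic formula for the number of monic integer polynomials of height at most $H$ with Galois group $G$.
    If $G$ occurs over $\QQ$, the main term is an explicit constant times $H(\log H)^u$, with the single exception of $\AGL(1,p)$.
    In that case the exponent of $H$ is $1+3/(p-1)$, and it follows that almost all irreducible solvable equations of large prime degree are those of de Moivre.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}
The basic question of the large box model is how often each permutation group arises as the Galois group of a polynomial.
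Write $H(f)$ for the largest absolute value of a coefficient of $f\in\ZZ[x]$, and $B_n(H)$ for the set of monic $f\in\ZZ[x]$ of degree $n$ with $H(f)\le H$.
For a group $G\le S_n$ acting on $[n]:=\{1,\ldots,n\}$, put
\[
    B(H;G):=\{f\in B_n(H): f\text{ is separable and }\Gal(f)\text{ is conjugate to }G\text{ in }S_n\}.
\]
Bhargava \cite{Bh} proved van der Waerden's conjecture that $|B(H;G)|\ll H^{n-1}$ for $G\neq S_n$.
For transitive $G\ne S_n$ and $n\ge 40$, a power saving was obtained in \cite{ACD}.
The true order of magnitude of $|B(H;G)|$ is known for few transitive groups.

In this paper we find the asymptotic behaviour of $|B(H;G)|$ for all primitive groups of large degree whose order is not too large.

\subsection*{Primitive actions}

Following \cite{Bh}, a primitive group is \emph{non-elemental} of type $(r,m,k)$ if it is contained in $S_m\wr S_r$ acting on $r$-tuples of $k$-subsets of $[m]$, where $k\le m/2$ and $(r,k)\ne(1,1)$.
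Otherwise it is \emph{elemental}.
Let $G\neq A_n,S_n$ be primitive.
For non-elemental $G$, Bhargava \cite[Corollary~3]{Bh} bounded $|B(H;G)|$ with exponent $O(\sqrt n\log^2n)$, and Ben-Porath \cite{BP1} lowered this exponent by using the action of $G$ on sets of roots.
For elemental $G$, Bhargava obtained the exponent $n-c'n/\log^2n$ and Lemke Oliver \cite[Corollary~1.3]{LO} the exponent $n-c'n/\log n$.
Very recently Ben-Porath \cite[Theorem~1.3]{BP2} deduced from the uniform Bombieri--Lang theorem of Alp\"oge et al.\ that
\begin{equation}
\label{eq:previous}
    |B(H;G)|\ll H^7
\end{equation}
in all cases, and reported a formal proof with exponent $11/2+\epsilon$.

Let $\mathcal F(G)$ be the set of isomorphism classes of number fields $L$ of degree $n$ whose Galois closure has group $G$ in its action on the embeddings of $L$.
Denote by $D_L$ the absolute value of the discriminant of $L$, by $(r_1(L),r_2(L))$ its signature, and by $u_L=r_1(L)+r_2(L)-1$ its unit rank.

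\begin{thm}
\label{thm:primitive}
    There are absolute constants $c>0$ and $n_0$ with the following property.
    Let $G$ be a primitive group of degree $n\ge n_0$ with $|G|\le 2^{n^c}$, and assume that $G$ is not $\AGL(1,p)$ with $n=p$ prime.
    Assume that $\mathcal F(G)\neq\emptyset$, and put $u:=\max_{L\in\mathcal F(G)}u_L$.
    Then, as $H\to\infty$,
    \begin{equation}
    \label{eq:main}
        |B(H;G)|\sim c_G\,H(\log H)^u,\qquad
        c_G:=\frac1{u!}\sum_{\substack{L\in\mathcal F(G)\\ u_L=u}}\frac{2^{r_1(L)}(2\pi)^{r_2(L)}}{|\Aut L|\sqrt{D_L}},
    \end{equation}
    and the series converges.
\end{thm}

If $\mathcal F(G)$ is empty then so is $B(H;G)$.
Thus, for these groups, Theorem~\ref{thm:primitive} replaces \eqref{eq:previous} by the correct exponent, the correct power of the logarithm and the leading constant.
The proof does not use any form of the Bombieri--Lang conjecture.
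It does use the classification of finite simple groups.

We describe the scope of the theorem.
By Mar\'oti \cite[Theorem~1.1]{Ma}, a primitive group of degree $n>24$ has order less than $n^{1+\log_2n}$, unless it lies between $A_m^r$ and $S_m\wr S_r$ in an action as above, with $(r,k)=(1,1)$ allowed.
Hence, for large $n$, the condition $|G|\le 2^{n^c}$ holds for every elemental group other than $A_n$ and $S_n$, for every solvable primitive group, and for every non-elemental group with $rk$ larger than an absolute constant.
The groups containing $A_m^r$ with $rk$ bounded, and in particular $A_n$, are not treated here.
We have not computed $c$ or $n_0$.

\subsection*{Solvable equations of prime degree}

By a theorem of Galois, an irreducible polynomial of prime degree $p$ is solvable by radicals if and only if its group is contained in $\AGL(1,p)$.
The classical examples are the de Moivre polynomials
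\begin{equation}
\label{eq:de-moivre}
    D_p(x-s,a)+b,\qquad s,a,b\in\QQ,
\end{equation}
where the Dickson polynomial $D_p$ is defined by $D_p(\rho+a/\rho,a)=\rho^p+(a/\rho)^p$.
Chow and Dietmann \cite{CD} bounded the number of irreducible solvable quintics by $O(H^{3.91})$, and used de Moivre quintics for a lower bound.
For the cyclic group $C_p$, Lemke Oliver and Thorne \cite{LOT} obtained the exponent $3-2/p+\epsilon$, and Bhargava \cite[Corollary~5]{Bh} the exponent $2$.

\begin{thm}
\label{thm:solvable}
    Let $p\ge n_0$ be prime, and let $\mathcal A_p$ be the area of the region
    \[
        \{(s,a)\in\RR^2:|\partial_sD_p(s,a)|\le1\}.
    \]
    Then $0<\mathcal A_p<\infty$ and
    \[
        |B(H;\AGL(1,p))|\sim 2\mathcal A_p\,H^{1+3/(p-1)}.
    \]
    The same formula counts the irreducible $f\in B_p(H)$ that are solvable by radicals.
    All but $O(H(\log H)^{p-1})$ of them have the form \eqref{eq:de-moivre}.
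\end{thm}

\subsection*{Methods}
As in \cite{LOT,BP1}, we sort polynomials by the fields they generate.
As in \cite{BP2}, we view them as rational points on subvarieties of $\Aff^n/G$.
A single field already contributes more than $H$ polynomials, so the task is to show that only a small power of $H$ fields are relevant.
There are three steps.

First we show that, outside a fixed subvariety $Z$ of dimension $o(n)$, the product of the ramified primes is a very small power of $H$.
We count the fields with so little ramification by the determinant method of Bombieri--Pila \cite{BoP} and Heath-Brown \cite{HB}, applied to polynomials whose values are highly divisible by every ramified prime.
The counting of monomials and the use of generalized Wronskians in this step are modelled on the proof of Roth's theorem.

Next, the determinant method applied to a few roots at a time covers the points of $Z$ by few subvarieties.
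A Sylvester--Gallai argument in the style of \cite{BDWY} shows that their dimension is absolutely bounded.

Finally, we show that such a subvariety comes from a single field, is a curve, or has large degree.
In the last case we cut it down further, in the manner of Ellenberg, Lawrence and Venkatesh \cite{ELV}.
Among the curves only lines matter, and the de Moivre polynomials arise from them.

\subsection*{Organization}
Section~\ref{sec:groups} contains the group theory and the combinatorics.
Section~\ref{sec:varieties} studies the varieties on which the tuples of roots may lie.
Section~\ref{sec:counting} contains the counting arguments.
Theorems~\ref{thm:primitive} and~\ref{thm:solvable} are proved in Section~\ref{sec:proofs}.

\section{Group actions}
\label{sec:groups}

\subsection*{Definitions and notation}

Throughout the paper, $c>0$ is a sufficiently small absolute constant, $n$ is sufficiently large in terms of $c$, and
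\[
    P:=\lceil n^c\rceil,\qquad G\le S_n\text{ is primitive},\qquad |G|\le 2^P.
\]
In particular $G$ does not contain $A_n$, and chains of subgroups of $G$ have length at most $P$.
The constants implied by $O$, $\ll$ and $\asymp$ may depend on $n$, unless they are called absolute.
Recall that every nontrivial normal subgroup of $G$ is transitive.

For a permutation $g$, let $\ind(g)$ be $n$ minus the number of cycles of $g$, and put
\[
    \iota:=\frac1n\min_{1\ne g\in G}\ind(g).
\]

\begin{lemma}
\label{lem:index}
    Every $1\neq g\in G$ has $P$ conjugates, not necessarily distinct, that generate a transitive group, and $\iota\ge 1/(2P)$.
    If $G$ is elemental, then $g$ moves at least $n/3$ points, and $\iota\ge 1/6$.
\end{lemma}

\begin{proof}
    The normal closure of $g$ is transitive and is generated by at most $P$ conjugates of $g$.
    The indices of generators of a transitive group add up to at least $n-1$.
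    The last assertion is \cite[Theorem~2]{LS}.
\end{proof}

\subsection*{Primitive groups}

\begin{definition}
    We say that $G$ \emph{has a short orbital} if it has an orbit of size at most $n^{19/10}$ on ordered pairs of distinct points.
    We say that $G$ is \emph{linear} if $[n]$ can be identified with a subset of $\PP^{d-1}(\FF_q)$ on which $G$ acts by collineations, in such a way that $d\ge100$, $n\ge q^{d-4}$, and no hyperplane contains more than $q^{-1/2}n$ of the $n$ points.
\end{definition}

\begin{prop}
\label{prop:groups}
    There is an absolute constant $b_0\ge 43$, independent of $c$, such that the following hold whenever $G$ has no short orbital.
    \begin{enumerate}
        \item $G$ is elemental.
        \item Either $G$ is affine and its point stabilizer is a primitive linear group, or the socle of $G$ is $T$ or $T^2$ for a nonabelian simple group $T$ that is not alternating.
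        \item Either $|G|\le n^{b_0-1}$ or $G$ is linear.
    \end{enumerate}
\end{prop}

\begin{proof}
    In this proof implied constants are absolute.
    To exhibit a short orbital it suffices to find a point $\omega$ and a nonempty set of at most $n^{9/10}$ other points that is preserved by the stabilizer of $\omega$.
    If $G$ has a nontrivial conjugacy class of size at most $n^{9/10}$, the images of $\omega$ under this class provide such a set.

    If $G$ has type $(r,m,k)$, take the $rk(m-k)\le n^{9/10}$ tuples obtained from $\omega$ by exchanging one letter in one coordinate.
    This proves (1).
    By the O'Nan--Scott theorem \cite[Chapter~4]{DM}, $G$ is therefore affine, simple diagonal or almost simple.

    Suppose that $G$ is affine of degree $p^d$.
    Its point stabilizer preserves no direct sum decomposition, by (1).
    If $d<100$ then $|G|\le n^{100}$.
    Otherwise the inclusion $\FF_p^d\subset\PP^d(\FF_p)$ shows that $G$ is linear.

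    Suppose that $G$ is diagonal with socle $T^r$, so that $n=|T|^{r-1}$.
    The class of $(t,1,\ldots,1)$ has at most $r|T|$ elements, which forces $r=2$ and $|G|\le n^4$.
    Taking $t$ to be a $3$-cycle shows that $T$ is not alternating.

    Suppose that $G$ is almost simple with socle $T$.
    If $T=A_m$, the class of $3$-cycles forces $n<m^4$.
    The point stabilizer is then intransitive on $[m]$ by \cite[Theorems~5.2A and~5.2B]{DM}, so $G$ acts on $k$-subsets, which has been excluded.
    This proves (2).
    By Liebeck's theorem \cite{Li}, either $|G|<n^9$, or $T$ is classical with natural module $\FF_q^d$ and $G$ acts on an orbit of subspaces, or (for $T=\mathrm{PSL}_d(q)$) on pairs of subspaces of complementary dimensions.
    Here a symplectic group in characteristic $2$ may be viewed as an orthogonal group acting on hyperplanes.
    Every proper subgroup of $T$ has index at least $q^{1/2}$, and at least $q^{d-3}$ when $d$ is large \cite[\S5.2]{KL}.
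    Since $|G|\le q^{O(d^2)}$, we may assume that $d$ exceeds any given absolute constant.

    Passing to complements or to the dual space, let $e\le d/2$ be the dimension of the subspaces, or the smaller dimension in the case of pairs.
    The order formulas for classical groups give $n\ge q^{3d-O(1)}$ for subspaces with $e\ge3$ and for pairs with $e\ge2$.
    These cases are excluded by the class of long root elements, which has at most $q^{2d}$ members.
    For subspaces with $e=2$ and pairs with $e=1$ we have $n\ge q^{2d-O(1)}>q^d$, so two of the planes meet, or two of the pairs have a common member.
    At most $q^{d+2}$ planes meet a given plane, and at most $2q^d$ pairs have a member in common with a given pair.
    So these cases are excluded too.

    Hence $[n]$ is a set of at least $q^{d-3}$ points in a projective space, which we replace by their span.
    Let $\mu$ be the uniform probability measure on the nonzero vectors representing these points.
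    By Parseval's identity $\sum_\xi|\widehat\mu(\xi)|^2\le q^4$.
    If $\ker\xi$ contains a proportion $\theta>q^{-1/2}$ of the points, then $\widehat\mu(\xi)=(q\theta-1)/(q-1)\ge q^{-2}$.
    There are thus at most $q^8$ such hyperplanes, so $T$ fixes each of them.
    As $T$ is transitive, such a hyperplane would contain all $n$ points.
    Therefore there is none, and $G$ is linear.
\end{proof}

\subsection*{Invariant matroids}

Let $\MM$ be a $G$-invariant matroid of rank $k\ge1$ on $[n]$.
Write $\rk(X\mid R):=\rk(X\cup R)-\rk(R)$.
Averaging $|gB\cap X|$ over $g\in G$, for a basis $B$, gives
\begin{equation}
\label{eq:rank}
    \rk(X)\ge k|X|/n\qquad\text{for all }X\subset[n].
\end{equation}
The parallel classes of $\MM$ form a block system.
Hence, if $k\ge2$, any two distinct points are independent.

Call a tuple of $j\le b_0$ distinct points \emph{sparse} if its $G$-orbit has size at most $n^{j-1/10}$.

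\begin{prop}
\label{prop:sparse}
    Assume that $\MM$ is representable over $\CC$ and that every sparse tuple is dependent.
    Then $k\le k_0$, for an absolute constant $k_0$.
    If $G$ has a short orbital, then $k=1$.
\end{prop}

\begin{proof}
    A short orbital gives a dependent pair, so $k=1$.
    If $|G|\le n^{b_0-1}$ then all $b_0$-tuples are sparse, so $k<b_0$.
    By Proposition~\ref{prop:groups} we may assume that $G$ is linear, and also that $k\ge2^{14}$.
    At most $43n^{42}q^{42}$ tuples of $43$ points are linearly dependent over $\FF_q$, so such tuples of distinct points are sparse.

    Let $\Omega\subset\FF_q^d$ be the set of the $N=(q-1)n$ nonzero vectors representing the points, and let $\mu$ be the uniform probability measure on $\Omega$.
    Choose a tuple $I$ of $40$ points independently at random, and let $U\subset\FF_q^d$ be its span.
    A given $\xi\neq0$ vanishes on $U$ with probability at most $q^{-20}$, and $\sum_\xi|\widehat\mu(\xi)|^2\le q^4$.
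    By \eqref{eq:rank}, $I$ is dependent in $\MM$ with probability at most $1600/k$.
    So we may fix an independent $I$ with
    \[
        \sum_{0\ne\xi\perp U}|\widehat\mu(\xi)|^2\le2^{-14}.
    \]
    Let $\nu$ be the average number of elements of $\Omega$ in a coset of $U$.
    Call a coset good if it contains between $\nu/2$ and $2\nu$ of them.
    By Parseval's identity and Chebyshev's inequality, all but a proportion $2^{-12}$ of the cosets are good.
    Hence at least $N^2\nu/16$ triples in $\Omega^3$ have their entries in good cosets and their sum in $U$.
    Two entries of such a triple leave at most $2\nu$ choices for the third.

    By \eqref{eq:rank}, at most $81N^2/k$ pairs in $\Omega^2$ have rank less than $2$ over $I$.
    After discarding the triples that contain such a pair, at least $N^2\nu/32$ remain.
    Each of them forms a sparse tuple together with $I$, so it is a circuit of the contraction $\MM/I$.
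    Now repeatedly delete any vector lying in fewer than $N\nu/64$ triples, together with these triples.
    We are left with a nonempty $X\subset\Omega$ in which every vector lies in at least $N\nu/64$ triples, and any two vectors lie together in at most $12\nu$.
    In particular $|X|\ge N/768$.

    By \cite[Theorem~1]{BDWY}, if a complex matrix with $m$ columns has at most $3$ nonzero entries in each row and at least $\kappa$ in each column, and the supports of two columns meet in at most $t$ rows, then its kernel has dimension at most $(3tm/2\kappa)^2$.
    Apply this to the matrix of linear relations given by the remaining triples in a representation of $\MM/I$.
    It follows that $\rk(X\mid I)\le1152^2$.
    By \eqref{eq:rank}, $k/768\le 40+1152^2$.
\end{proof}

\begin{lemma}
\label{lem:colouring}
    Assume that $k\ge n/P^4$.
    Then there are an independent set $I$ and a colouring $a:I\to\{0,1\}$ such that, for every $1\ne g\in G$,
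    \[
        X_g:=|\{i\in I: gi\in I,\ a(gi)\ne a(i)\}|\ge n/P^{31}.
    \]
\end{lemma}

\begin{proof}
    We first claim that if $g\ne1$ and $|R|\le n/P^{11}$, then $\rk(\{i,gi\}\mid R)=2$ for at least $n/P^6$ points $i$.
    Suppose not.
    Take conjugates $g_1,\ldots,g_P$ of $g$ as in Lemma~\ref{lem:index}, let $R_1,\ldots,R_P$ be the corresponding translates of $R$, and let $\Phi$ be the closure of their union.
    Then $\rk\Phi\le n/P^{10}$, so $|\Phi|\le n/P^6$ by \eqref{eq:rank}.
    The graph with edges $\{i,g_ji\}$ is connected.
    Delete the edges $\{i,g_ji\}$ of rank $2$ over $R_j$ and the edges meeting $\Phi$, at most $3n/P^5$ in all.
    Every remaining edge joins two points that are parallel over $\Phi$.
    Hence $k\le\rk\Phi+1+3n/P^5<n/P^4$, a contradiction.

    Give each $i\in[n]$ a uniform random time $t_i\in[0,1]$ and a uniform random colour, all independent.
    Let $R:=\{i:t_i\le P^{-12}\}$, and let $I$ consist of the $i\in R$ that are not in the closure of the points with earlier times.
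    Then $I$ is independent.
    If $i,gi\in R$ and $\{i,gi\}$ has rank $2$ over $R\setminus\{i,gi\}$, then $i,gi\in I$.
    The rank condition does not depend on the times and colours of $i$ and $gi$, and it is implied by $\rk(\{i,gi\}\mid R)=2$.
    Since $|R|\le n/P^{11}$ with probability at least $1/2$, the claim gives $\mathbb E X_g\ge n/(4P^{30})$.

    Deleting or inserting one point of $R$ changes the membership in $I$ of at most one other point.
    So changing the time and colour of one point changes $X_g$ by at most $6$.
    By the bounded differences inequality, $X_g<n/P^{31}$ has probability at most $\exp(-n/(1152P^{60}))<1/|G|$.
\end{proof}

\section{Varieties of roots}
\label{sec:varieties}

\subsection*{Definitions and notation}

Fix $\Qbar\subset\CC$, and let $S_n$ permute the coordinates $x_1,\ldots,x_n$ of $\Aff^n\subset(\PP^1)^n$.
A \emph{$G$-point} is a tuple $\alpha$ of $n$ distinct algebraic integers whose orbit under $\Gal(\Qbar/\QQ)$ equals $G\alpha$.
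Put
\[
    f_\alpha:=\prod_i(x-\alpha_i),\qquad M(\alpha):=\prod_i\max(1,|\alpha_i|)\asymp H(f_\alpha).
\]
We call $H(f_\alpha)$ the height of $\alpha$.
The elements of $B(H;G)$ are exactly the $f_\alpha$ with $\alpha$ a $G$-point of height at most $H$.

A closed set is \emph{bounded} if it is cut out by polynomials of degree $O(1)$, with arbitrary coefficients.
A bounded set has $O(1)$ irreducible components, each of them bounded.

\begin{definition}
    A \emph{$G$-variety} is an irreducible closed $V\subset\Aff^n_{\Qbar}$, contained in no diagonal $x_i=x_j$, whose Galois conjugates are exactly its translates $gV$ with $g\in G$.
    Its stabilizers in $G$ and in $S_n$ are denoted by $G_V$ and $S_V$.
    A $G$-point \emph{belongs to} $V$ if it lies on $V$ and on no other translate $gV$.
\end{definition}

Let $V$ be a $G$-variety of dimension $k$.
Galois conjugation preserves both $G_V$ and the matroid $\MM_V$ of algebraic dependence of $x_1,\ldots,x_n$ on $V$.
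Hence $G_V$ is normal in $G$, so it is trivial or transitive, and $\MM_V$ is $G$-invariant.
This matroid has rank $k$, and the differentials $dx_i$ at a general point represent it over $\CC$.

\begin{lemma}
\label{lem:stratify}
    Let $W\subset\Aff^n$ be bounded, $G$-stable and defined over $\QQ$.
    Then there are $O(1)$ bounded $G$-varieties $V\subset W$ such that every $G$-point of $W$ belongs to one of them.
    If $G_V=1$, all $G$-points belonging to $V$ generate the same field.
\end{lemma}

\begin{proof}
    Suppose that the $G$-point $\alpha$ lies on only one component $V$ of $W$.
    If $\sigma\alpha=g\alpha$, then $\sigma V$ and $gV$ are both the unique component through this point.
    So $V$ is a $G$-variety and $\alpha$ belongs to it.
    The points on two or more components form a bounded $G$-stable set of smaller dimension, defined over $\QQ$, and we conclude by induction.
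    If $G_V=1$ and $\alpha$ belongs to $V$, then $\sigma\alpha=\alpha$ if and only if $\sigma V=V$.
    Hence $\QQ(\alpha)$ is the field of definition of $V$.
\end{proof}

Let $\overline V$ be the closure of $V$ in $(\PP^1)^n$, let $\mathcal L=\OO(1,\ldots,1)$, and let $\pi:(\PP^1)^n\to\PP^n$ send a tuple to the binary form with these roots.
The map $\overline V\to\pi(\overline V)$ has degree $|S_V|$, so
\begin{equation}
\label{eq:delta}
    \delta(V):=\frac{\mathcal L^k\cdot\overline V}{|G_V|}=[S_V:G_V]\deg\pi(\overline V)
\end{equation}
is a positive integer.

\subsection*{Varieties of large dimension}

Write $C_L$ for the product of the primes that ramify in a number field $L$.

\begin{prop}
\label{prop:large}
    There are $O(1)$ bounded $G$-varieties of dimension less than $n/P^4$ such that every $G$-point $\alpha$ outside them satisfies
    \[
        C_{\QQ(\alpha_1)}\ll M(\alpha)^{4P^{33}/n}.
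    \]
\end{prop}

\begin{proof}
    For $S\subset[n]$ let $A_S(x)$ be the matrix of values, at the points $gx$ with $g\in G$, of the squarefree monomials in the variables indexed by $S$.
    Let $Z\subset\Aff^n$ be the set where $A_S(x)$ has rank less than $|G|$ for all $S$ with $|S|\le P^{33}$.
    It is bounded, $G$-stable and defined over $\QQ$.

    Let $\alpha\notin Z$ be a $G$-point and put $K:=\QQ(\alpha)$.
    The square of a nonzero maximal minor of some $A_S(\alpha)$ is the discriminant of $|G|$ integers of $K$.
    Therefore
    \[
        C_K^{|G|/2}\le D_K\ll\prod_{g\in G}\prod_{j\in S}\max(1,|(g\alpha)_j|)^2=M(\alpha)^{2|S||G|/n}.
    \]
    This is the required bound, since $C_K=C_{\QQ(\alpha_1)}$.

    By Lemma~\ref{lem:stratify}, it remains to show that $Z$ contains no $G$-variety $V$ of dimension at least $n/P^4$.
    Apply Lemma~\ref{lem:colouring} to $\MM_V$.
    The projection $\overline V\to(\PP^1)^I$ is dominant, hence surjective, so there is $\beta\in\overline V$ with $\beta_i=a(i)$ for $i\in I$.
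    For $g\ne h$ there are at least $n/P^{31}$ coordinates in which one of $g\beta,h\beta$ is $0$ and the other is $1$.
    As $|G|^2e^{-P^2}<1$, a random choice yields a set $S$ of size at most $P^{33}$ that contains such a coordinate for every $g\neq h$.

    For $h\in G$ and $j\in S$ choose a linear form on the $j$th factor $\PP^1$ that is nonzero at $(h\beta)_j$ and, if $(h\beta)_j\in\{0,1\}$, vanishes at $1-(h\beta)_j$.
    The product of these forms over $j\in S$ is nonzero at $g\beta$ exactly when $g=h$.
    So the homogenized matrix $A_S$ has rank $|G|$ at $\beta$, and hence on a dense open subset of $\overline V$.
\end{proof}

\subsection*{Varieties of small degree}

\begin{lemma}
\label{lem:lefschetz}
    For every $d$ there is $N=N(d)$ with the following property.
    Let $\Delta\subset\PP^2_\CC$ be a curve of degree at most $d$, and let $y\in U:=\PP^2\setminus\Delta$.
    For an irreducible curve $E$ of degree at most $d$ having $y$ as a smooth point, let $E^\circ$ be the smooth locus of $E\cap U$.
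    Then, with at most $N$ exceptions $E$, the image of $\pi_1(E^\circ,y)$ has index at most $N$ in $\pi_1(U,y)$.
\end{lemma}

\begin{proof}
    The triples $(\Delta,y,E)$ form a variety depending only on $d$.
    A morphism of complex varieties is a topologically locally trivial fibration over a dense Zariski open set \cite[Corollaire~5.1]{Ve}.
    So the variety of triples has a finite stratification such that the curves $E^\circ$ form a locally trivial fibration over each stratum.
    Fix $(\Delta,y)$.
    The number and the degrees of the irreducible components of the fibres of the strata over $(\Delta,y)$ are bounded in terms of $d$.
    The components that are points give the exceptions.

    Let $B$ be any other component, and let $\mathcal E\to B$ be the family of the $E^\circ$.
    It has connected fibres, and the section $y$, which is contracted by $\mathcal E\to U$.
    Hence $\pi_1(E^\circ)$ and $\pi_1(\mathcal E)$ have the same image in $\pi_1(U)$, for each $E\in B$.
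    The map $\mathcal E\to U$ is dominant, so it is a fibration over a dense Zariski open $U'\subset U$, and $\pi_1(U')$ surjects onto $\pi_1(U)$.
    The index of the image is therefore at most the number of connected components of a general fibre, which is bounded in terms of $d$.
\end{proof}

\begin{prop}
\label{prop:degree}
    Assume that $G$ is elemental, and let $V$ be a $G$-variety of dimension $k\ge2$ with $G_V\ne1$.
    Then $n$ is bounded in terms of $\delta:=\delta(V)$ alone.
\end{prop}

\begin{proof}
    We first show that $\ind(h)\ge n/(12\,\delta!)$ for $1\ne h\in S_V$.
    By \eqref{eq:delta}, the core $G'$ of $G_V$ in $S_V$ has index at most $\delta!$, so its orbits have size at least $n/\delta!$.
    If $h$ centralizes $G'$, its support is a union of such orbits.
    Otherwise some commutator of $h$ with an element of $G'$ is a nontrivial element of $G$, and $h$ moves at least $n/6$ points by Lemma~\ref{lem:index}.
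    The bound follows in both cases.

    Put $Y:=\pi(\overline V)$, of degree at most $\delta$, and $X:=\{(f,a)\in Y\times\PP^1:f(a)=0\}$.
    Since $S_V$ is transitive, $X$ is irreducible.
    Choose a general linear projection $Y\to\PP^k$ and a general plane $\Pi\subset\PP^k$.
    By Bertini's theorem the preimages $Y_\Pi$, $X_\Pi$ and $V_\Pi$ of $\Pi$ are irreducible surfaces.
    Let $\Delta\subset\Pi$ be the branch curve of the normalization of $X_\Pi$.

    The degree of $\Delta$ is the number of branch points on a general line.
    The preimage of this line in $Y$ is a curve of degree at most $\delta$, whose normalization has at most $\delta^2$ branch points over the line.
    On this normalization the discriminant of $f$ has at most $2n\delta$ zeros.
    It vanishes to order at least $n/(12\,\delta!)$ wherever the cover given by the roots ramifies.
    Hence $\deg\Delta\le d:=\delta^2+24\,\delta\cdot\delta!$.

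    Take a general $y\in\Pi$ and a point $\beta\in V_\Pi$ above it.
    Near $\beta$ we may regard the $x_i$ as holomorphic functions on $\Pi$.
    Their differentials at $y$ are pairwise independent, because pairs are independent in $\MM_V$ and $\Pi$ is general.
    The curve $a=\beta_i$ in $X_\Pi$ is isomorphic to a hyperplane section of $Y_\Pi$.
    So its component through $(\pi(\beta),\beta_i)$ maps with degree at most $\delta$ onto a curve $E_i\subset\Pi$ of degree at most $\delta$.
    These curves are components of members of a one-parameter family, so their singular points fill at most a curve, and $E_i$ is smooth at the general point $y$.
    Its tangent line there is $\ker dx_i$.
    Thus $E_1,\ldots,E_n$ are distinct.

    The group $\pi_1(\Pi\setminus\Delta,y)$ acts transitively on the fibre of $X_\Pi$ over $y$, which has at least $n$ points.
    The group $\pi_1(E_i^\circ,y)$ has an orbit of size at most $\delta$, so its image has index at least $n/\delta$.
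    By Lemma~\ref{lem:lefschetz}, $n\le\delta N(d)$.
\end{proof}

\subsection*{Lines}

Let $V$ be a $G$-variety with $\dim V=\delta(V)=1$ and $G_V\ne1$.
By \eqref{eq:delta}, $S_V=G_V$ and $\pi(V)$ is a line, defined over $\QQ$.
We call it a \emph{$G$-line}.
It consists of the polynomials $f_0+tv$, where $f_0\in\QQ[x]$ is monic of degree $n$, and the \emph{direction} $v\in\ZZ[x]$ has degree less than $n$ and coprime coefficients.
The rational function $\varphi=-f_0/v$ has degree $n$ and geometric monodromy group $G_V$.
Its Galois closure is the smooth projective model $\widetilde V$ of $V$.

\begin{lemma}
\label{lem:genus}
    The genus $\gamma$ of $\widetilde V$ is at most $1$.
\end{lemma}

\begin{proof}
    By Hurwitz's bound on automorphisms, it suffices to prove $84(\gamma-1)<|G_V|$.

    Suppose that $G$ has a short orbital.
    It defines a directed graph of out-degree at most $n^{9/10}$, which is strongly connected by primitivity.
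    Starting from $\CC(x_1)\supset\CC(t)$, adjoin the $x_j$ one at a time along edges.
    Each step $F'=F(x_j)$ has degree at most $n^{9/10}$, and at most $P$ steps are nontrivial.
    Since $[\CC(x_j):\CC(t)]=n$, the Castelnuovo--Severi inequality gives
    \[
        \frac{\operatorname{genus}(F')}{[F':\CC(t)]}\le\frac{\operatorname{genus}(F)}{[F:\CC(t)]}+n^{-1/10}.
    \]
    Hence $\gamma\le Pn^{-1/10}|G_V|<|G_V|/84$.

    Otherwise apply Proposition~\ref{prop:groups}, noting that $G_V$ contains a minimal normal subgroup of $G$.
    Only finitely many nonabelian, non-alternating simple groups are composition factors of monodromy groups of rational functions \cite{FM}.
    So $G$ is affine of degree $p^d$, with primitive linear point stabilizer, and $G_V=\FF_p^d\rtimes G_0$ with $G_0$ normal in that stabilizer.

    If $p>85$ we argue as in \cite{GT}.
    A nontrivial element fixes at most $n/p$ points, so a branch cycle of order $e$ has index at least $n(1-1/e)(1-1/p)$.
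    These indices add up to $2n-2$.
    Therefore
    \[
        \frac{2\gamma-2}{|G_V|}=-2+\sum\Bigl(1-\frac1e\Bigr)<\frac2{p-1}<\frac1{42}.
    \]

    Finally let $p\le85$.
    By Clifford's theorem $\FF_p^d$ is a sum of copies of one faithful irreducible $G_0$-module $U$.
    Then $\varphi$ has an indecomposable factor with affine monodromy group $U\rtimes G_0$.
    By \cite[Theorem~1.1]{NZ}, an indecomposable rational function of large degree with affine monodromy has degree $p$ or $p^2$.
    So $|U|$, and with it $|G_0|$, is absolutely bounded.
    By Lemma~\ref{lem:index}, $\varphi$ has fewer than $12$ branch points, so $G_V$ is generated by $12$ elements.
    Hence $d$ is absolutely bounded, which is impossible for large $n$.
\end{proof}

\begin{prop}
\label{prop:lines}
    \leavevmode
    \begin{enumerate}
        \item The sum of $1/H(v)$ over the $G$-lines with nonconstant direction $v$ converges.
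        \item If a $G$-line has constant direction, then $n=p$ is prime, $G=\AGL(1,p)$, and the rational points of the line have the form \eqref{eq:de-moivre}.
    \end{enumerate}
\end{prop}

\begin{proof}
    By Lemma~\ref{lem:genus}, and since $|G_V|\ge n>60$, the group $G_V$ has an abelian normal subgroup $A$ of rank at most $2$ with cyclic quotient of order $e\le6$.
    It consists of the rotations if $\gamma=0$, and of the translations if $\gamma=1$.
    So $G_V$ is solvable, and $G$ is affine with socle $\FF_p^d\le G_V$.
    Then $n\le6p^2$, so $p$ is large and $\FF_p^d\le A$.
    A regular abelian group is its own centralizer, so $A=\FF_p^d$.

    The map $x_1:\widetilde V\to\PP^1$ is the quotient by a point stabilizer, which is cyclic of order $e$, and the $x_i$ are the functions $x_1\circ g$ with $g\in A$.
    An element of $G_V\setminus A$ either inverts $A$, or acts on it as a nontrivial automorphism of an elliptic curve, which has at most $4$ fixed points.
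    It therefore centralizes no nontrivial element of $A$, and distinct point stabilizers meet trivially.
    Hence, for a fixed $1\ne g_0\in A$, the map $(x_1,x_1\circ g_0)$ is birational onto an irreducible curve $E\subset\PP^1\times\PP^1$ of bidegree $(e,e)$, different from the diagonal.

    Let $\Sigma\subset\PP^1$ consist of the branch points of $x_1$ and the images under $x_1$ of the fixed points of $A$.
    Then $|\Sigma|\le4$.
    The set $\Sigma$ is determined by the line, so it is Galois stable.
    Conversely, $\Sigma$ leaves $O(1)$ possibilities for the cyclic cover $x_1$ and for $A$, hence for the line.

    Let $z\in\widetilde V$ lie over $t=\infty$.
    The points $x_1(gz)$ with $g\in A$ are the roots of $v$, regarded as a binary form of degree $n$, and $\infty$ is among them.

    Suppose that $v$ is nonconstant and $H(v)\le R$.
    The roots are not all equal, so $A$ does not fix $z$, and the orbit $Az$ is free.
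    The logarithmic Weil heights of the roots add up to at most $\log R+O(1)$.
    So for at least half of the $g\in A$, both coordinates of the image of $gz$ in $E$ have height at most $(4/n)\log R+O(1)$.
    These give at least $n/12\ge73$ distinct points.
    Any other curve of bidegree $(e,e)$ meets $E$ in at most $72$ points, so the equation of $E$ is the solution of $73$ linear equations.
    Each point of $\Sigma$ is a zero of the discriminant of this equation in the second variable, or of its restriction to the diagonal.
    Thus the points of $\Sigma$ have degree at most $4$ and height at most $(c_1/n)\log R+O(1)$, with $c_1$ absolute.
    As $n$ is large, there are $O(R^{1/2})$ possibilities for $\Sigma$, and (1) follows.

    Suppose that $v$ is constant.
    The stabilizer of $z$ is then transitive, so $\gamma=0$, $n=p$ and $e\le2$.
    For a suitable coordinate $\rho$ on $\widetilde V$, the group $A$ acts by $p$th roots of unity and $x_1=s+\rho+a/\rho$, with $a=0$ exactly when $e=1$.
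    Hence $f_0-D_p(x-s,a)$ is constant, and comparing coefficients gives $s,a\in\QQ$.
    With a suitable labelling and a primitive $p$th root of unity $\zeta$, we have on $V$
    \[
        \frac{x_2-s}{x_1-s}=\zeta\quad(e=1),\qquad \frac{x_1+x_3-2s}{x_2-s}=\zeta+\zeta^{-1}\quad(e=2).
    \]
    So $V$ has at least $(p-1)/e$ Galois conjugates.
    Their number is $[G:G_V]$, whence $|G|\ge p(p-1)$ and $G=\AGL(1,p)$.
\end{proof}

\section{Counting points and fields}
\label{sec:counting}

\subsection*{Definitions and notation}

For each prime $\ell$ fix a prime $\mathfrak l$ of $\Qbar$ above it.
Two $G$-points are \emph{congruent modulo $\ell$} if their $G$-orbits have the same reduction modulo $\mathfrak l$.
We say that $\ell$ is \emph{good} for $\alpha$ if it does not divide the discriminant of $f_\alpha$.
We use two simple facts.

\begin{enumerate}
    \item[(F1)] Fix $\theta,c_1>0$. There are $O_{\theta,c_1}(1)$ primes $\ell$ with $c_1H^\theta\le\ell\ll_{\theta,c_1} H^\theta$ such that one of them is good for each $G$-point of height at most $H$.
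    \item[(F2)] The $G$-points on a bounded set of dimension at most $k$ fall into $O(\ell^k)$ classes modulo $\ell$.
\end{enumerate}

The first holds because the discriminant is a nonzero integer of size $O(H^{2n})$.
For the second, any $k+1$ coordinates satisfy a relation of degree $O(1)$ on the set, which can be scaled to have nonzero reduction modulo $\mathfrak l$.
These reductions define a bounded set of dimension at most $k$ over $\overline{\FF}_\ell$.
Its image under $\pi$ has $O(\ell^k)$ points over $\FF_\ell$, and contains the reduction of $f_\alpha$.

In products over the places $v$ of a number field, the absolute values are normalized as for the absolute Weil height.
We write $\|\cdot\|_v$ for the maximum norm.

\subsection*{The determinant method}

\begin{lemma}
\label{lem:determinant}
    Let $I$ be a tuple of $j$ distinct points whose $G$-orbit has size $o$.
    Let $\Gamma$ be a vector of integer polynomials in the variables indexed by $I$, and let $T\ge1$ be an integer.
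    Let $\mathcal S$ be a set of $G$-points, all congruent modulo $\ell$, such that $\ell$ is good for each $\alpha\in\mathcal S$ and $\prod_{v\nmid\ell}\|\Gamma(\alpha)\|_v\le B$.
    If $\ell^{T/2}/B$ exceeds a constant depending only on $n$ and $T$, then the vectors $\Gamma(\alpha)$ with $\alpha\in\mathcal S$ span a space of dimension less than $m:=2o(j+1)^{T-1}$ over $\Qbar$.
\end{lemma}

\begin{proof}
    Otherwise some $m$ of these vectors have a nonzero $m\times m$ minor $\Delta$.
    It lies in the field generated by the $m$ points, which is Galois and unramified at $\ell$.
    Let $v\mid\ell$.
    Since Galois conjugation preserves the $G$-orbit of each point, the tuples $(\alpha_i)_{i\in I}$ take at most $o$ values modulo $v$.
    Two tuples with the same value are congruent modulo $\ell$ in the local ring at $v$.
    There are at most $(j+1)^{T-1}$ monomials of degree less than $T$ in $j$ variables.
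    By Taylor expansion, the matrix is therefore congruent modulo $\ell^T$ to an integral matrix of rank at most $m/2$.
    So $\ell^{Tm/2}$ divides $\Delta$, and the product formula gives $1\le m!\,B^m\ell^{-Tm/2}$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:cut}
    Let $\mathcal I$ be a family of tuples of distinct points, and let $\theta>0$ depend only on $n$.
    Assume that $2j(2o)^{1/j}\le\theta n$ whenever $I\in\mathcal I$ has length $j$ and orbit size $o$.
    Then the $G$-points of height at most $H$ on a bounded set of dimension at most $k$ belong to $O(H^{k\theta})$ bounded $G$-varieties $V$ such that every $I\in\mathcal I$ is dependent in $\MM_V$.
\end{lemma}

\begin{proof}
    We may replace the set by the union of its translates under $G$.
    By (F1) and (F2), the points are covered by $O(H^{k\theta})$ sets $\mathcal S$, each $G$-stable and contained in one class modulo a good prime $\ell\ge c_1H^\theta$, with $c_1$ as large as we wish.
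    For $I\in\mathcal I$ put $J:=\lfloor(2o)^{1/j}\rfloor$.
    Let $\Gamma$ consist of the $(J+1)^j>2o$ monomials of degree at most $J$ in each variable indexed by $I$.
    By transitivity,
    \[
        \prod_{v\nmid\ell}\|\Gamma(\alpha)\|_v=M(\alpha)^{jJ/n}\ll H^{\theta/2}.
    \]
    By Lemma~\ref{lem:determinant} with $T=1$, a nontrivial combination of these monomials vanishes on $\mathcal S$.
    Let $d=O(1)$ bound the degrees of these relations.
    The common zeros of all polynomials of degree at most $d$ vanishing on $\mathcal S$ form a $G$-stable set defined over $\QQ$.
    Apply Lemma~\ref{lem:stratify} to it.
\end{proof}

\subsection*{Fields with little ramification}

The different of $L\in\mathcal F(G)$ divides $n!\,C_L$.
Moreover $v_p(D_L)$ is at least $n$ minus the number of orbits of an inertia group at $p$, with equality if $p>n$.
Hence
\begin{equation}
\label{eq:disc}
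    D_L\ge C_L^{\iota n}.
\end{equation}

\begin{prop}
\label{prop:fields}
    The number of $L\in\mathcal F(G)$ with $C_L\le R$ is $O(R^{n/P^{37}})$.
\end{prop}

In this subsection $J:=P^{162}$.
Since $c$ is small, $J^2/n\to0$ as $n\to\infty$.

\begin{lemma}
\label{lem:concentration}
    Let $z_1,\ldots,z_n$ be a basis of the linear forms, with weights $w_1,\ldots,w_n\in[0,1]$ of mean $\overline w$.
    Let $\Gamma(z,w)$ be the span of the monomials $z^m$ of degree $J$ with $|\langle m,w\rangle-J\overline w|\le P^{82}$.
    Its codimension in the space of forms of degree $J$ is at most $2e^{-P^2/8}$ times the dimension of that space.
\end{lemma}

\begin{proof}
    A uniformly random monomial of degree $J$ is produced by $J$ draws from a P\'olya urn that starts with one ball for each variable.
    The mean weight $A_t$ of the balls after $t$ draws is a martingale with increments at most $1/n$, and $\langle m,w\rangle-J\overline w=(n+J)(A_J-A_0)$.
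    Since $J\le n$, Azuma's inequality gives the result.
\end{proof}

\begin{lemma}
\label{lem:wronskian}
    Let $\Gamma$ be a space of complex polynomials of degree at most $J$ in $n$ variables, of dimension at least $\frac12\binom{n+J}J$.
    There is a hypersurface $Z_\Gamma$ such that, for every irreducible $W\not\subset Z_\Gamma$ of dimension at least $n/P^{40}$, the restriction of $\Gamma$ to $W$ has dimension at least $2^{P^{122}/2}$.
\end{lemma}

\begin{proof}
    Fix a graded monomial order and a basis $F=(F_a)$ of $\Gamma$.
    Let $\Delta$ be the set of exponents $m$ such that the vector $\partial^mF$ is not a $\CC(x_1,\ldots,x_n)$-linear combination of the $\partial^{m'}F$ with $m'<m$.
    Then $|\Delta|=\dim\Gamma$.
    Differentiating a relation shows that if $m\notin\Delta$, then $m+e_i\notin\Delta$ for each unit vector $e_i$.
    So the monomials with exponents in $\Delta$ are closed under taking divisors.

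    Let $Z_\Gamma$ be the zero set of the generalized Wronskian $\det(\partial^mF_a)_{m\in\Delta}$, and take $y\in W\setminus Z_\Gamma$.
    Each $m\in\Delta$ is the exponent of the lowest monomial in the Taylor expansion at $y$ of some element of $\Gamma$.
    The lowest monomials at $y$ of the polynomials vanishing on $W$ generate an initial ideal of the tangent cone, which has dimension $\dim W$.
    So there is a set $I$ of $\dim W$ variables such that this ideal contains no monomial in these variables alone.
    Hence $\dim\Gamma|_W$ is at least the number of $m\in\Delta$ supported on $I$.

    With probability tending to $1$ as $n\to\infty$, a random monomial of degree at most $J$ is squarefree of degree $J$.
    By Chebyshev's inequality it then involves, again with probability tending to $1$, at least $J/(2P^{40})=P^{122}/2$ variables from $I$.
    So some $m\in\Delta$ involves that many variables from $I$, and its divisors give the bound.
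\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fields}]
    \emph{Step 1: invariants.}
    We use invariants of the kind constructed by Lemke Oliver \cite{LO}.
    Relabel so that $1,\ldots,b$ have trivial pointwise stabilizer, with $b\le P$.
    Let $\Theta_j$ be the sum of the $G$-orbit of $x_1^jx_2^{j-1}\cdots x_j$ for $j\le b$, and of $x_1^{b+1}x_2^b\cdots x_b^2x_j$ for $j>b$.
    These monomials are the lexicographic leading terms of the $\Theta_j$, and their exponent vectors are linearly independent.
    So $\Theta=(\Theta_1,\ldots,\Theta_n)$ has nonzero Jacobian determinant, and $\deg\Theta_j\le(P+2)^2$.

    \emph{Step 2: a box.}
    Let $L\in\mathcal F(G)$ with $C:=C_L\le R$.
    Embed $L$ in $\CC^n$, ordering the embeddings so that the Galois group permutes them as $G$.
    Let $y_1,\ldots,y_n$ be the forms $x_i$ for the real embeddings and $x_i\pm x_j$ for the conjugate pairs.
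    After dropping factors $\sqrt{-1}$, they make $\OO_L$ a lattice in $\RR^n$.
    It has a basis $b_1,\ldots,b_n$ of lengths $\lambda_1\le\cdots\le\lambda_n$ with $\lambda_1\gg1$ and $\prod\lambda_i\asymp\sqrt{D_L}$.
    Its dual under the trace form lies in $(n!\,C)^{-1}\OO_L$, so $\lambda_n\ll C$ by transference.

    Apply Gaussian elimination to $b_1,\ldots,b_n$, always pivoting on a largest coordinate, and renumber the $y_i$ in the order of the pivots.
    This gives vectors $b_j^*\in b_j+\sum_{i<j}\RR b_i$ of length $O(\lambda_j)$ whose first $j-1$ coordinates vanish.
    Subtracting integer combinations of earlier vectors, we may assume that $b_j=b_j^*+\sum_{i<j}c_{ij}b_i^*$ with $|c_{ij}|\le1$.
    Then $|y_i(b_j)|\ll\lambda_i$ for all $i,j$.
    Hence there are $w_i\in\{0,1/J,\ldots,1\}$, of mean $\overline w$, with
    \begin{equation}
    \label{eq:box}
        |y_i(b_j)|\ll C^{w_i},\qquad C^{J\overline w}\ll C\,D_L^{J/2n}.
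    \end{equation}
    There are $O(1)$ possibilities for $(y,w)$, so we may fix one.

    \emph{Step 3: a space of polynomials.}
    Let $\tau\in G$ have order $e'$, and let $\zeta$ be a primitive $e'$th root of unity.
    For each cycle of $\tau$, of length $e$ and with a chosen point $i$, and for $0\le j<e$, consider the form
    \[
        \sum_{a\bmod e}\zeta^{-aje'/e}x_{\tau^ai},\qquad\text{with weight }j/e.
    \]
    These forms are a basis over $\ZZ[\zeta,1/n!]$, and their weights add up to $\ind(\tau)/2$.
    Intersect the spaces of Lemma~\ref{lem:concentration} attached to these weighted bases, for all $(\tau,\zeta)$, and to $(y\circ g,w)$, for all $g\in G$.
    There are at most $2|G|^2$ spaces, and they are permuted by Galois conjugation.
    So the intersection is defined over $\QQ$ and has dimension at least $\frac12\binom{n+J}J$.
    Fix a basis $\Gamma$ of it, consisting of integer polynomials.

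    Choose an integer combination $\alpha=\alpha_L$ of the $b_j$, with coefficients $O(1)$, that avoids $Z_\Gamma$, the diagonals and the zeros of the Jacobian of $\Theta$.
    It is a $G$-point with coordinates $O(R)$, and it determines $L$.
    By \eqref{eq:box}, the entries of $\Gamma(g\alpha)$ are $O(C^{1+P^{82}}D_L^{J/2n})$ for all $g\in G$.

    Let $p>n$ divide $C$, and fix a place of $\Qbar$ above $p$.
    The ramification is tame.
    A generator of inertia sends $\alpha_i$ to $\alpha_{\tau i}$ for some $\tau\in G$ of order $e'$, and multiplies $p^{1/e'}$ by a primitive $e'$th root of unity $\zeta$.
    It then multiplies the value at $\alpha$ of the above form by $\zeta^{je'/e}$.
    This value is integral, so it is divisible by $p^{j/e}$ at our place.
    As $\ind(\tau)=v_p(D_L)$, the entries of $\Gamma(\alpha)$ have $p$-adic valuation at least $Jv_p(D_L)/2n-P^{82}$.
    The primes $p\le n$ contribute $O(1)$ to $D_L$.
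    So the powers of $D_L$ cancel, and for every good prime $\ell$,
    \[
        \prod_{v\nmid\ell}\|\Gamma(\alpha)\|_v\ll R^{1+2P^{82}}.
    \]

    \emph{Step 4: counting.}
    By (F1) and (F2), the points $\alpha_L$ fall into $O(R^{5n/P^{38}})$ classes modulo good primes $\ell\ge c_1R^{5/P^{38}}$.
    Apply Lemma~\ref{lem:determinant} with $I=(1,\ldots,n)$ and $T=P^{120}$.
    The vectors $\Gamma(\alpha_L)$ from one class span a space $E$ with
    \[
        \dim E<2|G|(n+1)^T<2^{P^{122}/2}.
    \]
    By Lemma~\ref{lem:wronskian}, the components of the bounded set $\{x:\Gamma(x)\in E\}$ that contain a point $\alpha_L$ have dimension less than $n/P^{40}$.
    So the points $\Theta(\alpha_L)\in\ZZ^n$ from this class lie on a bounded set of dimension less than $n/P^{40}$.
    Their coordinates are $O(R^{(P+2)^2})$, so their number is $O(R^{(P+2)^2n/P^{40}})$.
    Each has $O(1)$ preimages at which the Jacobian is nonzero.
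    The result follows, since $5P^{-38}+(P+2)^2P^{-40}\le P^{-37}$.
\end{proof}

\subsection*{Polynomials with a given field}

For $L\in\mathcal F(G)$ let $N_L(H)$ be the number of $f\in B(H;G)$ with $\QQ[x]/(f)\cong L$.
Part (1) below sharpens \cite[Proposition~2.2]{LOT} in our setting.
Part (2) is a variant of the known count of integers of bounded Weil height; compare \cite{Wi}.

\begin{lemma}
\label{lem:one-field}
    Let $L\in\mathcal F(G)$ and $H\ge2$.
    \begin{enumerate}
        \item Uniformly in $L$, we have $N_L(H)\ll\bigl(H^{1-\iota/4}+HC_L^{-\iota n/4}\bigr)(\log H)^{u_L}$.
        \item For fixed $L$, as $H\to\infty$,
        \[
            N_L(H)\sim\frac{2^{r_1(L)}(2\pi)^{r_2(L)}}{u_L!\,|\Aut L|\sqrt{D_L}}\,H(\log H)^{u_L}.
        \]
    \end{enumerate}
\end{lemma}

\begin{proof}
    Let $\sigma_1,\ldots,\sigma_n$ be the embeddings of $L$, ordered as before.
    The $\beta\in\OO_L$ with $\prod_i\max(1,|\sigma_i\beta|)\ll H$ are covered by $O((\log H)^{u_L})$ boxes $|\sigma_i\beta|\le T_i$.
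    Here the $T_i\ge1$ are powers of $2$, equal for conjugate embeddings, and $\prod_iT_i\asymp H$.

    Suppose that one box contains $N$ integers, spanning a $\QQ$-space $U$ of dimension $k$.
    Choose $k$ of them that generate a sublattice of $U\cap\OO_L$ of the largest possible finite index $m$.
    With respect to these, all $N$ integers have coordinates in $[-1,1]$, so $N\le3^km$.
    Extend a basis $\beta_1,\ldots,\beta_k$ of $U\cap\OO_L$ to a basis of $\OO_L$, and put $A:=(\sigma_i\beta_j)$.
    Let $\Delta$ be a nonzero $k\times k$ minor of the first $k$ columns, with set of rows $I$.
    The corresponding minor of the $k$ chosen integers is $\pm m\Delta$.
    Taking norms from the Galois closure,
    \[
        m^{|G|}\,|\mathrm{N}(\Delta)|\ll\prod_{g\in G}\prod_{i\in gI}T_i\asymp H^{k|G|/n}.
    \]
    The matrix $n!\,C_LA^{-1}$ is integral.
    By Jacobi's formula for complementary minors, $(n!\,C_L)^{n-k}\Delta/\det A$ is an algebraic integer, and so is $\Delta$.
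    Therefore
    \[
        N\ll H^{k/n}\min\bigl(1,\ C_L^{n-k}D_L^{-1/2}\bigr).
    \]
    If $n-k\ge\iota n/4$ this is at most $H^{1-\iota/4}$.
    Otherwise it is at most $HC_L^{-\iota n/4}$, by \eqref{eq:disc}.
    This proves (1).

    For (2), let constants depend on $L$, and note that $u_L\ge1$.
    By primitivity every $\beta\in\OO_L\setminus\ZZ$ generates $L$, and each $f$ has $|\Aut L|$ roots in $L$.
    The relevant $\beta$ having a conjugate of modulus less than $2^n$ lie in $O((\log H)^{u_L-1})$ boxes, each containing $O(H)$ integers.
    For the other $\beta$, the height of the characteristic polynomial is the absolute value of the norm.
    Let $R_L$ be the regulator and $w_L$ the number of roots of unity.
    By the unit theorem, a principal ideal of norm $m$ has
    \[
        \frac{w_L(\log m)^{u_L}}{u_L!\,R_L}+O\bigl((\log 2m)^{u_L-1}\bigr)
    \]
    generators all of whose conjugates have modulus at least $2^n$.
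    The number of principal ideals of norm at most $H$ is asymptotic to $2^{r_1}(2\pi)^{r_2}R_LH/(w_L\sqrt{D_L})$.
    Partial summation gives (2).
\end{proof}

\section{Proof of main results}
\label{sec:proofs}

Both theorems follow from one description of $B(H;G)$.

\subsection*{A covering by fields and lines}

\begin{prop}
\label{prop:covering}
    For every $H\ge2$ there are $O(H^{\iota/8})$ fields $L\in\mathcal F(G)$ and $O(H^{\iota/8})$ $G$-lines such that all but $O(H^{2/3})$ of the $f\in B(H;G)$ define one of these fields or lie on one of these lines.
\end{prop}

\begin{proof}
    Consider the $G$-points of height at most $H$.
    By Proposition~\ref{prop:fields}, those outside the varieties of Proposition~\ref{prop:large} define $O(H^{4/P^4})$ fields.
    This is acceptable, since $\iota\ge1/(2P)$.

    To each variety of Proposition~\ref{prop:large} apply Lemma~\ref{lem:cut}, with all tuples of length $P+1$ and $\theta=4(P+1)/n$.
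    This gives $O(H^{5/P^3})$ bounded $G$-varieties of dimension at most $P$.
    To each of these apply Lemma~\ref{lem:cut} again, with the sparse tuples and $\theta=4b_0n^{-1/(10b_0)}\le P^{-4}$.
    The remaining points now belong to $O(H^{6/P^3})=O(H^{\iota/16})$ bounded $G$-varieties.
    By Proposition~\ref{prop:sparse}, their dimension is at most $k_0$, and at most $1$ if $G$ has a short orbital.

    Fix $J=O(1)$ such that the $G$-invariant sections of $\mathcal L^J$ embed $(\PP^1)^n/G$ in a projective space.
    Let $\psi$ be the corresponding map, given by the orbit sums of the monomials of degree at most $J$ in each variable.
    One of its coordinates is $1$.
    For a $G$-point $\alpha$ of height at most $H$, the coordinates of $\psi(\alpha)$ are integers of size $O(H^J)$.
    For a $G$-variety $V$ of dimension $k$, the variety $\psi(\overline V)$ is geometrically irreducible, is defined over $\QQ$, and has degree $J^k\delta(V)$.

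    We use two uniform bounds.
    By Broberg's theorem \cite{Br}, in the form stated in \cite[\S2]{ELV}, the rational points of height at most $B$ on an irreducible variety of dimension $k$ and degree $d$ in $\PP^N_\QQ$ lie on $O_{N,d,\epsilon}(B^{(k+1+\epsilon)/d^{1/k}})$ divisors defined over $\QQ$, each of degree $O_{N,d,\epsilon}(1)$.
    By Pila's theorem \cite{Pi}, an irreducible curve of degree $d$ in $\Aff^N$ has $O_{N,d,\epsilon}(B^{1/d+\epsilon})$ integer points with coordinates in $[-B,B]$.

    Suppose that one of our varieties $V$ has dimension $k\ge2$ and $G_V\ne1$.
    Then $G$ has no short orbital, so it is elemental.
    As $n$ is large and $k\le k_0$, Proposition~\ref{prop:degree} gives $(k+2)/\delta(V)^{1/k}\le1/(100k_0)$.
    Apply Broberg's theorem to $\psi(\overline V)$, and Lemma~\ref{lem:stratify} to the preimages of the divisors.
    This replaces $V$ by $O(H^{1/(100k_0)})$ bounded $G$-varieties of smaller dimension.
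    We repeat this at most $k_0$ times.
    The total cost is $O(H^{1/100})=O(H^{\iota/16})$, by Lemma~\ref{lem:index}.

    We are left with $O(H^{\iota/8})$ bounded $G$-varieties $V$, each of which has $G_V=1$ or is a curve.
    If $G_V=1$, the points belonging to $V$ define $O(1)$ fields $L$, by Lemma~\ref{lem:stratify}.
    A curve with $G_V\ne1$ and $\delta(V)=1$ gives a $G$-line.
    A curve with $\delta(V)\ge2$ contains $O_\epsilon(H^{1/2+\epsilon})$ of the points, by Pila's theorem applied to $\psi(V)$.
    Since $1/2+\iota/8<2/3$, the result follows.
\end{proof}

\subsection*{Primitive actions}

\begin{proof}[Proof of Theorem~\ref{thm:primitive}]
    For later use, we allow $G=\AGL(1,p)$ for the moment.
    Since $\iota n/4\ge n/(8P)>n/P^{37}$, Proposition~\ref{prop:fields} shows that
    \[
        \eta(R):=\sum_{L\in\mathcal F(G),\ C_L>R}C_L^{-\iota n/4}
    \]
    is finite and tends to $0$ as $R\to\infty$.
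    By \eqref{eq:disc}, the series in \eqref{eq:main} converges.

    Apply Proposition~\ref{prop:covering}.
    A line with direction $v$ contains at most $1+2H/H(v)$ elements of $B_n(H)$.
    By Proposition~\ref{prop:lines}(1), the lines with nonconstant direction contribute $O(H)$.
    By Lemma~\ref{lem:one-field}(1), the fields with $C_L>R$ contribute $O\bigl((H^{1-\iota/8}+\eta(R)H)(\log H)^u\bigr)$.
    Hence the number of $f\in B(H;G)$ that lie on no $G$-line with constant direction is at most
    \begin{equation}
    \label{eq:upper}
        \sum_{C_L\le R}N_L(H)+O\bigl(H+\eta(R)H(\log H)^u\bigr).
    \end{equation}

    Now assume that $G\ne\AGL(1,p)$.
    By Proposition~\ref{prop:lines}(2), $|B(H;G)|$ is at most \eqref{eq:upper}.
    It is also at least the sum in \eqref{eq:upper}, which has finitely many terms.
    Divide by $H(\log H)^u$, let $H\to\infty$ using Lemma~\ref{lem:one-field}(2) and $u\ge1$, and then let $R\to\infty$.
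    This gives \eqref{eq:main}.
\end{proof}

\subsection*{Solvable equations of prime degree}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
    Every transitive subgroup of $\AGL(1,p)$ is primitive of order less than $p^2$.
    By \eqref{eq:upper} and Proposition~\ref{prop:lines}(2), all but $O(H(\log H)^{p-1})$ of the irreducible solvable $f\in B_p(H)$ have group $\AGL(1,p)$ and the form \eqref{eq:de-moivre}.
    It remains to count the polynomials of this form.

    Suppose that $f=D_p(x-s,a)+b\in\ZZ[x]$.
    The coefficients of $x^{p-1}$ and $x^{p-2}$ are $-ps$ and $\binom p2s^2-pa$, so $s,a\in\ZZ[1/p]$.
    Moreover,
    \begin{equation}
    \label{eq:derivative}
        f'=p\prod_{j=1}^{(p-1)/2}\bigl((x-s)^2-\varepsilon_j^2a\bigr),\qquad \varepsilon_j:=2\cos(\pi j/p),
    \end{equation}
    and the $\varepsilon_j$ are units.
    If $s$ or $a$ were not $p$-integral, then one root from each pair $s\pm\varepsilon_j\sqrt a$ would have $p$-adic absolute value at least $p^{1/2}$.
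    Gauss's lemma would give $p^{(p-1)/4}\le p$, which is false.
    So $s,a,b\in\ZZ$.
    Conversely, distinct integer triples give distinct integer polynomials.

    Let $\mathcal R_H\subset\RR^2$ be the set of $(s,a)$ for which the coefficients of $x,\ldots,x^{p-1}$ in $D_p(x-s,a)$ lie in $[-H,H]$.
    The coefficient of $x^j$ is homogeneous of degree $p-j$ when $s$ and $a$ have weights $1$ and $2$.
    By \eqref{eq:derivative}, the coefficients of $x$ and $x^2$ vanish together only at the origin.
    Hence $|s|,|a|\ll H^{2/(p-2)}$ on $\mathcal R_H$.
    By Davenport's lemma \cite{Da},
    \[
        |\mathcal R_H\cap\ZZ^2|=\operatorname{area}(\mathcal R_H)+O(H^{2/(p-2)}).
    \]
    After dividing $s$ by $H^{1/(p-1)}$ and $a$ by $H^{2/(p-1)}$, the sets $\mathcal R_H$ increase to the region in the theorem.
    Its area is positive.
    It is finite because, by \eqref{eq:derivative}, the slice at $s$ has length $O((1+|s|)^{3-p})$.
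    Therefore $|\mathcal R_H\cap\ZZ^2|\sim\mathcal A_pH^{3/(p-1)}$.

    Each such $(s,a)$ allows $2\lfloor H\rfloor+1$ values of the constant term, of which fewer than $p$ make $f$ inseparable.
    The roots of $f$ have the form $s+\zeta^i\rho+a\zeta^{-i}/\rho$, where $\rho^p$ satisfies a quadratic equation over $\QQ$.
    So the group of a separable $f$ is contained in $\AGL(1,p)$.
    An intransitive subgroup of $\AGL(1,p)$ has a fixed point, so a reducible separable $f$ has an integer root $x_0$.
    Then $|f(x_0)-f(0)|\le H$, so $x_0$ is within $H^{1/p}$ of a root of $f-f(0)$, a polynomial depending only on $(s,a)$.
    This excludes $O(H^{1/p})$ values of the constant term.

    Hence the number of irreducible $f\in B_p(H)$ of the form \eqref{eq:de-moivre} is asymptotic to $2\mathcal A_pH^{1+3/(p-1)}$, and all of them are solvable.
    Together with the first paragraph, this proves the theorem.
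\end{proof}

\end{document}
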